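\documentclass{amsart}
\usepackage{amssymb,stmaryrd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\hoare}[3]{\{#1\}\,#2\,\{#3\}}
\newcommand{\while}[2]{\mathsf{while}\ #1\ \mathsf{do}\ #2}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Par}{\mathsf{Par}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[The Full Logic of Dual Nondeterminism]{Completeness and
Incompleteness for the Full Logic of Angelic and Demonic Nondeterminism}
\author{Claude}
\date{Autonomous unpublished manuscript}

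\begin{abstract}
We study the propositional logic of angelic and demonic choice in its full
form, Parikh's Game Logic, where the players may exchange roles and either of
them may control a loop. With Scott's induction rule added, Parikh's calculus
is shown to be complete for consequence from arbitrary finite sets of
hypotheses. This extends Mamouras's completeness theorems for the weak and
strong Hoare theories of dual nondeterminism. We then show that an addition is
necessary: there is a valid Hoare assertion with a single loop that Parikh's
calculus does not derive. This refutes his completeness conjecture. More
generally, no Hilbert system with finitely many schematic axioms and rules
axiomatizes Game Logic. All three results hold for neighborhood models and for
Kripke models.
\end{abstract}

\maketitle

\section{Introduction}

A program that runs in an open system meets two kinds of choice.
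\emph{Demonic} choices are made by the environment, and the program has to be
correct however they are resolved. \emph{Angelic} choices may be resolved in
the program's favor. A program with both kinds is a two-player game. The Hoare
assertion $\hoare{p}{f}{q}$ then says that, from every state satisfying $p$,
the angel can play $f$ so that $q$ holds if the play ends.

Mamouras \cite{Mam16} gave complete calculi for the implications
\[
  \Phi,\Psi \Rightarrow \hoare{p}{f}{q},
\]
where $f$ is a while program with both kinds of choice, $\Phi$ is a set of
Boolean tests, and $\Psi$ is a set of Hoare assertions about atomic actions.
One calculus covers arbitrary atomic actions (the \emph{weak} theory), and
another covers atomic actions without angelic choices (the \emph{strong}
theory). The language is restricted in three ways. One cannot assume that a
compound program meets a specification. One cannot assert that the angel is
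able to make a loop terminate. Finally, the players never exchange roles.
Lifting these restrictions leads to Parikh's \emph{Game Logic}
\cite{Par83,Par85} with global hypotheses. Axiomatizing Game Logic is the first
open problem in the conclusion of \cite{Mam16}.

Parikh proposed a calculus for Game Logic and conjectured that it is complete.
Its only induction principle, \emph{bar induction}, is the dual of Hoare's
invariant rule. A proof of the conjecture was published in \cite{EHKMV19}, but
it depends on a cyclic proof system that Kloibhofer later showed to be
incomplete. Both \cite{Klo23} and \cite{AP24} list the conjecture as open.

\subsection*{Our Contribution}
We settle the conjecture and supply a rule that completes the calculus.
\begin{itemize}
\item[$-$]
Parikh's calculus with Scott's induction rule is sound and complete for
consequence from any finite set of formulas. Any set of atomic actions may be
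declared non-angelic (Theorem~\ref{thm:complete}). So both completeness
theorems of \cite{Mam16} extend to the full language and to arbitrary
hypotheses.
\item[$-$]
Parikh's conjecture is false (Corollary~\ref{cor:parikh}). There is a valid
assertion
\[
  \hoare{\top}{f_1;\while{\top}{f_2}}{\bot},
\]
with $f_1$ and $f_2$ loop-free, that his calculus does not derive. It remains
underivable when the axioms for non-angelic actions are added.
\item[$-$]
No finite set of schematic axioms and rules is sound and complete for Game
Logic, even if the rules are only required to preserve validity
(Theorem~\ref{thm:nonfinite}). Scott's rule escapes this theorem because it
discharges a hypothesis about a fresh letter.
\end{itemize}

\subsection*{Outline of paper}
We fix the language and the results that we cite in \S\ref{sec:prelim}. The
calculus is introduced in \S\ref{sec:calculus} and proved complete in
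\S\ref{sec:complete}. The counterexample to Parikh's conjecture is in
\S\ref{sec:parikh}, which can be read independently of \S\ref{sec:complete}.
It is extended to all finite calculi in \S\ref{sec:finite}. We discuss earlier
work in \S\ref{sec:related} and the remaining questions in
\S\ref{sec:conclusion}.

\section{Preliminaries: Games and Fixpoint Terms}
\label{sec:prelim}

\begin{definition}[The Syntax of Game Logic]
There are countably infinite sets of atomic tests $p$ and of atomic actions
$a$. Formulas and games are given by
\[
  \phi ::= p \mid \bot \mid \neg\phi \mid \phi\lor\phi \mid \dia{f}\phi,
  \qquad
  f ::= a \mid \phi? \mid f;f \mid f\sqcup f \mid f^d \mid f^*.
\]
Here $\sqcup$ is angelic choice, $f^d$ exchanges the roles of the players, and
$f^*$ is repetition controlled by the angel. We abbreviate
\begin{gather*}
  \id=\top?,\qquad f\sqcap g=(f^d\sqcup g^d)^d,\qquad
  f^\times=((f^d)^*)^d,\\
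  \while{\phi}{f}=((\phi?;f^d)^*;(\neg\phi)?)^d,\qquad
  \hoare{\phi}{f}{\psi}=\phi\to\dia{f}\psi.
\end{gather*}
The empty angelic choice is $\bot?$, and the empty demonic choice is
$(\bot?)^d$.
\end{definition}

\begin{definition}[Algebras \& Models]
An \emph{algebra} is a Boolean algebra $B$ with an element $I(p)$ for each
atomic test and a monotone map $I(a)\colon B\to B$ for each atomic action. We
put $I(\dia{f}\phi)=I(f)(I(\phi))$ and
\begin{align*}
  I(\phi?)(X)&=I(\phi)\land X, &
  I(f\sqcup g)(X)&=I(f)(X)\lor I(g)(X),\\
  I(f;g)(X)&=I(f)(I(g)(X)), &
  I(f^d)(X)&=\neg I(f)(\neg X).
\end{align*}
The element $I(f^*)(X)$ is the least $Y$ with $X\lor I(f)(Y)\le Y$, if there is
one. A formula is \emph{true} in the algebra if its value is $1$.

A \emph{model} is an algebra whose carrier is the powerset of a nonempty set
$S$ of states. An action $a$ is \emph{non-angelic} in a model if
$I(a)(X)=\{u\mid r(u)\subseteq X\}$ for some $r\colon S\to\wp S$. For a set $D$
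of atomic actions, a \emph{$D$-model} is a model in which all members of $D$
are non-angelic. For a finite set $\Gamma$ of formulas, $\Gamma\models_D\phi$
means that $\phi$ is true in every $D$-model in which all of $\Gamma$ is true.
We call $\phi$ \emph{$D$-valid} if $\emptyset\models_D\phi$, and \emph{valid}
if it is $\emptyset$-valid.
\end{definition}

The weak theory of \cite{Mam16} is the case where $D=\emptyset$ and $\Gamma$
consists of $\Phi$, $\Psi$, and $\dia{a}\top$ for each action $a$ that occurs.
The strong theory is the case where $D$ contains all atomic actions. This last
choice of $D$ gives the Kripke semantics of Game Logic, up to exchanging each
$a$ with $a^d$.

\begin{definition}[Terms \& Width]
\emph{Terms} are the formulas of the monotone $\mu$-calculus in negation normal
form:
\[
  t ::= x \mid p \mid \neg p \mid \bot \mid \top \mid t\lor t \mid t\land t
  \mid \dia{a}t \mid \dia{a^d}t \mid \mu x.t \mid \nu x.t.
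\]
In an algebra, $\mu$ denotes the least prefixed point and $\nu$ the greatest
postfixed point, when they exist. The \emph{width} of a term is the largest
number of free variables in one of its subterms. An algebra is
\emph{$k$-closed} if every term of width at most $k$, with constants from the
algebra allowed, has a value under every assignment.

A \emph{game term} is a term in which every fixpoint has the form
$\mu x.(s\lor t)$ or $\nu x.(s\land t)$, where $x$ is not free in $s$ and no
variable other than $x$ is free in $t$. A term is \emph{guarded} if a modality
lies between each binder and each occurrence that it binds.
\end{definition}

Game terms are closed under substitution and under De Morgan duality. A game
term with at most one free variable has width at most $2$.

We use three published results. The first two concern the ordinary polymodal
$\mu$-calculus over Kripke structures.

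\begin{fact}[Finite Models \cite{Koz88}]\label{fact:fmp}
Every satisfiable formula of the $\mu$-calculus is satisfiable in a finite
Kripke structure.
\end{fact}

\begin{fact}[Evaluation Games \cite{EJ91}]\label{fact:game}
A closed formula holds at a state iff the angel wins the evaluation game from
there. The angel resolves disjunctions and diamonds, the demon resolves
conjunctions and boxes, and a variable is unfolded to the body of its binder.
The angel wins a finite play if it ends in a true literal or the demon cannot
move. She wins an infinite play if the outermost variable that is unfolded
infinitely often is bound by $\nu$.
\end{fact}

\begin{fact}[The Monotone $\mu$-Calculus \cite{ESV19}]\label{fact:esv}
Every valid formula of the $\mu$-calculus with one monotone modality is
derivable from propositional logic, the monotonicity rule for the modality, the
axiom $t[\mu x.t/x]\to\mu x.t$, and the rule that infers $\mu x.t\to s$ from
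$t[s/x]\to s$.
\end{fact}

\begin{observation}[Kripke Presentations]\label{obs:kripke}
A $D$-model on $S$ is presented by a Kripke structure on $S\uplus\wp S$. For
$a\in D$ use the given relation, and read $\dia{a}$ as $\Box_a$. For
$a\notin D$ put $u\to_a X$ iff $u\in I(a)(X)$, put $X\to_{\ni}v$ iff $v\in X$,
and read $\dia{a}$ as $\Diamond_a\Box_{\ni}$. Conversely, these readings turn
every Kripke structure into a $D$-model. So Fact~\ref{fact:game} applies to
$D$-models.

Moreover, \emph{if $\Gamma\not\models_D\phi$, then there is a finite
countermodel}. Indeed, a $\mu$-calculus formula says that $\phi$ fails here and
that $\Gamma$ holds at all points reachable by the steps $\to_a$ (for
$a\in D$) and $\to_a\to_{\ni}$ (for $a\notin D$). Here $a$ ranges over the
actions that occur. Apply Fact~\ref{fact:fmp} and keep the reachable points.
\end{observation}

\section{A Calculus for Game Logic}
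\label{sec:calculus}

Figure~\ref{fig:calculus} shows Parikh's calculus $\Par$ and our additions. We
write $\Gamma\vdash_D\phi$ for derivability in the whole system, and we omit
$D$ when it is fixed. Rule (scott) is the fixpoint induction of Scott and
de~Bakker \cite{SB69}. Bar induction asks for a \emph{predicate} that the loop
body preserves. Scott's rule asks for a \emph{property of predicates} that
passes from each approximant of the loop to the next.

\begin{figure}[t]
\raggedright
\textbf{Parikh's calculus $\Par$.} The axioms are the propositional tautologies
and
\begin{align*}
  \dia{\psi?}\phi&\leftrightarrow\psi\land\phi &
  \dia{f\sqcup g}\phi&\leftrightarrow\dia{f}\phi\lor\dia{g}\phi\\
  \dia{f;g}\phi&\leftrightarrow\dia{f}\dia{g}\phi &
  \dia{f^*}\phi&\leftrightarrow\phi\lor\dia{f}\dia{f^*}\phi\\
  \dia{f^d}\phi&\leftrightarrow\neg\dia{f}\neg\phi.
\end{align*}
The rules are
\[
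  \frac{\phi\qquad\phi\to\psi}{\psi}\ (\mathrm{mp})\qquad
  \frac{\phi\to\psi}{\dia{f}\phi\to\dia{f}\psi}\ (\mathrm{mon})\qquad
  \frac{\dia{f}\phi\to\phi}{\dia{f^*}\phi\to\phi}\ (\mathrm{bar}).
\]
\textbf{Non-angelic actions.} For $a\in D$:
\[
  \dia{a}\top\qquad\qquad
  \dia{a}\phi\land\dia{a}\psi\to\dia{a}(\phi\land\psi)
  \qquad(\mathrm{meet}).
\]
\textbf{Hypotheses.} All of the above may be used under any finite $\Gamma$.
The members of $\Gamma$ are axioms, and $\Gamma$ may be enlarged.

\medskip
\textbf{Scott induction.} For any formula $\theta(z)$, where the atomic test
$z$ does not occur in $\Gamma$, $f$ or $\phi$:
\[
  \frac{\Gamma\vdash\theta(\bot)\qquad
        \Gamma,\theta(z)\vdash\theta(\phi\lor\dia{f}z)}
       {\Gamma\vdash\theta(\dia{f^*}\phi)}\ (\mathrm{scott}).
\]
\caption{A sound and complete calculus for Game Logic with hypotheses.}
\label{fig:calculus}
\end{figure}

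\begin{theorem}[Soundness]\label{thm:sound}
If $\Gamma\vdash_D\phi$, then $\Gamma\models_D\phi$.
\end{theorem}
\begin{proof}
Only (scott) needs an argument. By Observation~\ref{obs:kripke} it suffices to
check its conclusion in a finite $D$-model of $\Gamma$. The premises show, by
induction on $n$, that $\theta(z)$ is true when $z$ denotes the $n$-th
approximant of $\dia{f^*}\phi$. In a finite model, one of these approximants is
the value of $\dia{f^*}\phi$.
\end{proof}

When the hypotheses are understood, we write $\phi\le\psi$ if $\phi\to\psi$ is
derivable, and $\phi\equiv\psi$ if both directions are. By (mon) and (bar),
$\phi\lor\dia{f}\psi\le\psi$ implies $\dia{f^*}\phi\le\psi$. An induction on
formulas and games then shows that equivalent formulas may be exchanged in any
context.

\begin{lemma}[Games \& Terms]\label{lem:terms}
The following hold, with equivalences derivable in $\Par$.
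\begin{enumerate}
\item
Game terms can be read as formulas, with variables read as atomic tests,
compatibly with substitution. The term $\mu x.(s\lor t)$ is read as
$\dia{f^*}s$, for a game $f$ with $\dia{f}\psi\equiv t[\psi/x]$ for all $\psi$.
The reading of $\nu$ is dual.
\item
For each game $f$ there is a game term $t_f$, with at most $x$ free, such that
$\dia{f}\psi\equiv t_f[\psi/x]$ for all $\psi$. Each formula is equivalent to a
closed guarded game term.
\item
In a $2$-closed algebra all formulas and games have values, $I(f)$ is the map
defined by $t_f$, and all theorems of $\Par$ are true.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), assign a game $f_t$ to each game term $t$ with at most one free
variable. The variable gives $\id$, and a literal or constant $t$ gives
$t?;(\bot?)^d$. The connectives $\lor,\land$ give $\sqcup,\sqcap$, and
$\dia{a}t$, $\dia{a^d}t$ give $a;f_t$, $a^d;f_t$. The fixpoints
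$\mu y.(s\lor t)$ and $\nu y.(s\land t)$ give $f_t^*;f_s$ and
$f_t^\times;f_s$.

For (2), use simultaneous induction on formulas and games. Composition is
substitution, $(\cdot)^d$ is De Morgan duality, and
$t_{f^*}=\mu y.(x\lor t_f[y/x])$. The other cases are immediate. Guardedness is
obtained from the inside out, as in \cite{Koz83}. Let $s$ and $t$ be guarded in
$\mu x.(s\lor t)$. Unfold the fixpoints of $t$ that are not under a modality
until none is left. This terminates, since the new copies lie under modalities.
Then replace by $\bot$ the occurrences of $x$ that are not under a modality.
The result $t'$ satisfies $t'\le t\le t'\lor x$. So $s\lor t$ and $s\lor t'$
have the same prefixed points. The case of $\nu$ is dual.

The same induction gives (3), because $t_f$ has width at most $2$. The axioms
and rules of $\Par$ only restate the definition of $I$.
\end{proof}

\section{Completeness Theorem: Arbitrary Hypotheses}
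\label{sec:complete}

We build a countermodel from a tableau annotated with names, in the style of
Jungteerapanich and Stirling \cite{Jun09,Sti13}. Each name stands for an
approximant of a least fixpoint. Scott's rule lets us choose these approximants
minimally, and this excludes infinite unfoldings of least fixpoints. A formula
$\chi$ is \emph{consistent over} $\Delta$ if $\Delta\nvdash\neg\chi$.

\begin{definition}[Grounded Formulas]
Let $F(z)=\psi\lor\dia{f}z$, and write $\mu F$ for $\dia{f^*}\psi$. For a
formula $\lambda$, write $\mu(\lambda\land F)$ for
$\dia{(\lambda?;f)^*}(\lambda\land\psi)$. This is provably the least fixpoint
of $z\mapsto\lambda\land F(z)$. We call $\lambda$ \emph{grounded} for $F$ if
$\lambda\le\mu(\lambda\land F)$.
\end{definition}

\begin{lemma}\label{lem:grounded}
The formulas $\bot$ and $\mu F$ are grounded. If $\lambda$ is grounded, then
$\lambda\equiv\mu(\lambda\land F)$ and $\lambda\le F(\lambda)$, and every
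$\lambda'$ with $\lambda\le\lambda'\le F(\lambda)$ is grounded.
\end{lemma}
\begin{proof}
Let $\delta=\mu(\mu F\land F)$. Then $F(\delta)\le F(\mu F)\le\mu F$, so
$F(\delta)\le\mu F\land F(\delta)\le\delta$. Hence $\mu F\le\delta$. If
$\lambda$ is grounded, then $\lambda\le\mu(\lambda\land F)\le\lambda$, so
$\lambda\equiv\lambda\land F(\lambda)$. Finally, let
$\delta'=\mu(\lambda'\land F)$. Then
$\lambda\le\mu(\lambda\land F)\le\delta'$, and therefore
$\lambda'\le\lambda'\land F(\lambda)\le\lambda'\land F(\delta')\le\delta'$.
\end{proof}

\begin{lemma}[Minimal Approximants]\label{lem:minimal}
Over $\Delta$, suppose that $\lambda$ is grounded for $F$, that $\chi(\lambda)$
is consistent, and that $\chi(\bot)$ is inconsistent. For a fresh atomic test
$z$ there is a finite $\Delta'\supseteq\Delta$ over which $z$ is grounded,
$z\le\lambda$, $\chi(z)$ is inconsistent, and $\chi(\lambda\land F(z))$ is
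consistent.
\end{lemma}
\begin{proof}
Let $\Delta'=\Delta\cup\{\theta(z)\}$, where
\[
  \theta(z)=\neg\chi(z)\land(z\to\lambda)\land(z\to\mu(z\land F)).
\]
Only the last assertion needs proof. Over $\Delta'$ we have
$z\le\lambda\land F(z)\le F(z)$, so $\lambda\land F(z)$ is grounded by
Lemma~\ref{lem:grounded}. If $\chi(\lambda\land F(z))$ were inconsistent, we
would have $\Delta'\vdash\theta(\lambda\land F(z))$. Since
$\Delta\vdash\theta(\bot)$, rule (scott) would give
$\Delta\vdash\theta(\mu(\lambda\land F))$. As
$\mu(\lambda\land F)\equiv\lambda$, this contradicts the consistency of
$\chi(\lambda)$.
\end{proof}

Fix $D$, $\Gamma$ and $\phi$ with $\Gamma\nvdash\phi$. Choose closed guarded
game terms $t_0\equiv\neg\phi$ and $\gamma\equiv\bigwedge\Gamma$ in which all
binders bind different variables. A \emph{subterm} is an occurrence of a
subterm in $t_0$ or $\gamma$. The binder of $x$ is written $\eta_x x.t_x$,
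where $\eta_x\in\{\mu,\nu\}$. Order the variables linearly so that outer
binders come first.

A \emph{name} is a natural number. When it is created, it is larger than all
names used before, and it is assigned to a $\mu$-variable $x$. We then call it
an \emph{$x$-name}. For a word $w$ of names, $w|x$ is obtained by deleting the
names of the variables that come after $x$.

\begin{definition}[Configurations]
A \emph{configuration} consists of a finite set $\Delta\supseteq\Gamma$, a
finite set of \emph{items} $(t,w)$, and two formulas $\beta_n,\lambda_n$ for
each name $n$ that occurs. In an item, $t$ is a subterm and $w$ is a word of
names. The construction will ensure three properties of words. Along a word,
the names increase and their variables weakly increase. A name is preceded by
the same word wherever it occurs. The word of $(t,w)$ contains only names of
variables whose binders properly enclose $t$.

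We define $F^w_x$ and $e_w(x)$ by recursion on $x$. The formula $F^w_x(z)$ is
$t_x$ with $z$ in place of $x$ and $e_w(y)$ in place of each other free
variable $y$. Moreover,
\[
  e_w(x)=\begin{cases}
    \beta_n &\text{if $n$ is the last $x$-name in $w$,}\\
    \eta_x z.F^w_x(z) &\text{if $w$ has no $x$-name.}
  \end{cases}
\]
The \emph{formula of the item} $(t,w)$ is $t$ with $e_w(y)$ in place of each
free variable $y$.

For an $x$-name $n$ preceded by the word $w$, let $F_n=F^w_x$. Let
$\kappa_n=\lambda_m$ if $w$ ends in an $x$-name $m$, and let
$\kappa_n=\mu F_n$ otherwise. We require the following over $\Delta$:
\begin{enumerate}
\item[(I1)] The conjunction of the formulas of the items is consistent.
\item[(I2)] For each name $n$ that occurs, $\lambda_n$ is grounded for $F_n$,
$\lambda_n\le\kappa_n$, and $\beta_n\le\kappa_n\land F_n(\lambda_n)$.
\end{enumerate}
To \emph{relax} $n$ is to set $\beta_n=\lambda_n=\kappa_n$. By
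Lemma~\ref{lem:grounded}, this establishes (I2) for $n$ if it holds for the
names that precede $n$.
\end{definition}

Let $\prec$ order the names first by their variables and then numerically. This
is a well-order. Extend it to words lexicographically, with the convention that
a word is \emph{larger} than its proper extensions.

\begin{definition}[Local Steps]
Given a configuration, we perform the first of the following steps that
applies.

\emph{Thinning.} If two items have the same subterm, delete the one with the
$\prec$-larger word.

\emph{Reset.} Suppose that an $x$-name $n$ occurs, and that it is followed by
an $x$-name in every word that contains it. Cut all these words just after $n$.
Then relax the remaining names greater than $n$, in increasing order. Let
$\chi(z)$ be the conjunction of the formulas of the items, computed with $z$ in
place of $\beta_n$. If $\chi(\bot)$ is consistent, set
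$\beta_n=\lambda_n=\bot$. Otherwise apply Lemma~\ref{lem:minimal} to $F_n$,
$\lambda_n$ and $\chi$. Replace $\Delta$ by $\Delta'$, and replace
$(\beta_n,\lambda_n)$ by $(\lambda_n\land F_n(z),\,z)$.

\emph{Expansion.} Replace $(s\land t,w)$ by $(s,w)$ and $(t,w)$. Or replace
$(s\lor t,w)$ by one of these two items, chosen so that (I1) is kept. Or
\emph{unfold} $x$ in an item $(x,w)$ or $(\eta_x x.t_x,w)$. If $\eta_x=\nu$,
the new item is $(t_x,w|x)$. If $\eta_x=\mu$, it is $(t_x,(w|x)n)$, where $n$
is a new, relaxed $x$-name.

A configuration is \emph{saturated} if no step applies.
\end{definition}

\begin{lemma}\label{lem:local}
The local steps are well defined and preserve \textup{(I1)} and \textup{(I2)}.
They reach a saturated configuration after finitely many steps.
\end{lemma}
\begin{proof}
Thinning and the Boolean expansions are clear. An item that is unfolded has the
formula $e_w(x)$. If $w$ has no $x$-name, the new formula is the unfolding of
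this fixpoint. If $m$ is the last $x$-name in $w$, the new formula is
$F_m(\lambda_m)$, and $\beta_m\le F_m(\lambda_m)$ by (I2).

For a reset of $n$, we must show that $\chi(\lambda_n)$ is consistent. Applying
(I2) along a word, we see that each $y$-name $m$ satisfies
\begin{equation}\label{eq:chain}
  \beta_m\le\mu F_m,\qquad
  \beta_m\le\lambda_{m'}\ \text{ for every $y$-name $m'$ that precedes $m$.}
\end{equation}
We claim that cutting, relaxing, and putting $\lambda_n$ in place of $\beta_n$
weakens every $e_w(y)$. The proof is by induction on $y$. By the induction
hypothesis, $F^w_y$ is weakened, and so are its fixpoints. This settles the
case where $w$ has no $y$-name. Otherwise let $m$ be the last $y$-name in $w$.
We have $m\ne n$, and if $m<n$ nothing changes. If $m>n$, the new value is
$\lambda_{m'}$ for the last $y$-name $m'\le n$ in $w$, or the new $\mu F^w_y$
if there is no such name. In both cases \eqref{eq:chain} gives the claim. So
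$\chi(\lambda_n)$ is consistent.

The choice of the new $\beta_n$ now gives (I1). The new pair satisfies (I2),
because the old $\lambda_n$ is below $\kappa_n$. No other name is affected by
this choice, since $n$ no longer precedes any name.

By guardedness, each subterm generates a finite tree of expansions. An
expansion decreases the total size of these trees. Thinning and resets do not
increase it, and they decrease the number of items or the total length of the
words.
\end{proof}

\begin{definition}[The Countermodel]
We construct a tree of configurations. The root has $\Delta=\Gamma$ and the
items $(t_0,\varepsilon)$ and $(\gamma,\varepsilon)$. An unsaturated
configuration has one child, given by a local step. The children of a saturated
configuration $K$ are listed below. In each child the indicated subterms keep
the words of the items that they come from, and $(\gamma,\varepsilon)$ is
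added.
\begin{itemize}
\item[$-$] For $a\notin D$ and each pair of items with subterms $\dia{a}s$ and
$\dia{a^d}t$, there is a child $K_{s,t}$ with the subterms $s$ and $t$.
\item[$-$] For $a\in D$ and each item with subterm $\dia{a^d}t$, there is a
child $K_t$ with the subterm $t$ and all $s$ such that $\dia{a}s$ is the
subterm of an item of $K$.
\end{itemize}
The children satisfy (I1) by (mon), (meet), and $\Delta\vdash\gamma$.

The states of the model are the saturated nodes. We write $\overline{K}$ for
the state that the local steps reach from a node $K$. An atomic test holds at a
state iff it is the subterm of an item there. For $a\in D$, the $a$-successors
of $K$ are the states $\overline{K_t}$. For $a\notin D$, we put
$K\in I(a)(X)$ iff $K$ has an item with subterm $\dia{a}s$ such that $X$
contains the set $U_s$ of all the states $\overline{K_{s,t}}$.
\end{definition}

\begin{lemma}[Finitely Many Resets]\label{lem:reset}
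On each branch of the tree, every name is reset only finitely often.
\end{lemma}
\begin{proof}
Otherwise let $n$ be the least name that is reset infinitely often. From some
point on, no smaller name is reset. After that point the formulas attached to
smaller names are constant, and $\beta_n,\lambda_n$ change only at resets of
$n$. In particular, $\lambda_n$ only becomes stronger.

A reset of $n$ after that point cannot set $\beta_n=\bot$. If it did, $n$ could
only be reset again after acquiring a new successor of its own variable $x$.
This requires unfolding an item $(x,w)$ whose formula is $\beta_n=\bot$,
contrary to (I1).

At these resets the formula $\chi(z)$ has only finitely many possible values,
up to the order and repetition of conjuncts. Indeed, all names greater than $n$
are relaxed. So a conjunct is determined by its subterm, by the names at most
$n$ in its word, and by the set of variables that have a greater name in that
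word. Take two resets with the same $\chi$. The first makes $\chi(\lambda_n)$
inconsistent. Since $\chi$ is monotone and $\lambda_n$ only becomes stronger,
$\chi(\lambda_n)$ is inconsistent at the second. This contradicts the proof of
Lemma~\ref{lem:local}.
\end{proof}

A \emph{trace} follows an item along a branch. At an expansion of that item, or
at a step from a saturated node, it passes to an item produced from it. At a
reset it passes to the cut item. If its item is deleted by thinning, it passes
to the surviving item.

\begin{lemma}[Traces]\label{lem:trace}
On a trace along an infinite branch, the first variable that is unfolded
infinitely often is a $\nu$-variable.
\end{lemma}
\begin{proof}
Suppose that it is a $\mu$-variable $x$. Call a word $v$ \emph{stable} if
$v|x=v$ and $v$ is a prefix of all but finitely many words on the trace. The
empty word is stable. We show that every stable $v$ has a stable extension.

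Go to a point after which $v$ is always a prefix, no variable before $x$ is
unfolded on the trace, and no name in $v$ is reset (Lemma~\ref{lem:reset}).
After the next unfolding of $x$, the word starts with $vm$, where the variable
of $m$ is not after $x$. Later expansions and resets preserve this prefix.
Thinning gives a $\prec$-smaller word that still starts with $v$, so it starts
with $vm'$ for some $m'\preceq m$. As $\prec$ is a well-order on names, the
name after $v$ is eventually constant.

So there are arbitrarily long stable words. But in a saturated configuration,
each $x'$-name is the last $x'$-name of some item, and there is at most one
item per subterm. Hence the number of names in a saturated configuration is
bounded. Since the branch has infinitely many saturated nodes, this is a
contradiction.
\end{proof}

\begin{theorem}[Completeness]\label{thm:complete}
For every set $D$ of atomic actions, every finite set $\Gamma$ of formulas, and
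every formula $\phi$, we have $\Gamma\models_D\phi$ iff $\Gamma\vdash_D\phi$.
\end{theorem}
\begin{proof}
One direction is Theorem~\ref{thm:sound}. For the other, let
$\Gamma\nvdash\phi$ and take the $D$-model constructed above. Suppose that a
node $K$ has an item with closed subterm $t$. The angel plays the evaluation
game from $(\overline K,t)$ by following a trace. She resolves each disjunction
as its expansion does. For $a\notin D$, she chooses $U_s$ at $\dia{a}s$. At
$\dia{a^d}s'$ she answers the demon's choice $U_s$ with
$\overline{K_{s,s'}}$. For $a\in D$, she chooses $\overline{K_{s'}}$ at
$\dia{a^d}s'$. Every move of the demon also continues the trace.

She wins the finite plays by (I1), and the infinite plays by
Lemma~\ref{lem:trace}. By Fact~\ref{fact:game}, $t$ holds at $\overline K$.
Thus $\gamma$ holds at every state and $\neg\phi$ holds at the first state.
\end{proof}

\section{First Incompleteness Theorem: Parikh's Calculus}
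\label{sec:parikh}

For each $k\ge2$ we give a valid formula $\varphi_k$ and a $k$-closed algebra
$\BB_k$ in which it is not true. The case $k=2$ refutes Parikh's conjecture.
The other cases are used in \S\ref{sec:finite}.

Fix $k\ge2$ and a prime $q\ge8k$, and let $J=\mathbb F_q^2$. For $j=(j_1,j_2)$
let
\[
  N(j)=\{(y,\,j_1y+j_2)\mid y\in\mathbb F_q\}\subseteq J.
\]
Each $N(j)$ has $q$ points, and the lines for different indices share at most
one point. We use the atomic actions $L=\{a_j,b_j\mid j\in J\}$.

\begin{definition}[The Formula $\varphi_k$]
Define the loop-free games
\begin{align*}
  P_j&=a_j, &
  \bar P_j&=a_j^d;\textstyle\bigsqcap_{i\in J}Q_i,\\
  Q_j&=b_j;(\id\sqcap P_j), &
  \bar Q_j&=b_j^d;\textstyle\bigsqcap_{i\in N(j)}Q_i,\\
  h&=\id\sqcap\textstyle\bigsqcap_{i\in J}Q_i, &
  g&=\textstyle\bigsqcup_{j\in J}\bigl(\bigsqcap_{i\ne j}\bar P_i\ \sqcap\
     \bigsqcup_{i\in N(j)}\bar Q_i\bigr).
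\end{align*}
Put $\varphi_k=\neg\dia{h}\dia{g^*}\bot$. In $\Par$ this formula is equivalent
to the Hoare assertion $\hoare{\top}{h^d;\while{\top}{g^d}}{\bot}$.
\end{definition}

\begin{lemma}[Validity]\label{lem:valid}
The formula $\varphi_k$ is valid.
\end{lemma}
\begin{proof}
Fix a model. The sets $X_\alpha=\bigcup_{\beta<\alpha}I(g)(X_\beta)$, for
ordinals $\alpha$, increase to $I(\dia{g^*}\bot)$. Write $P_j^\alpha$ for
$I(P_j)(X_\alpha)$, and similarly for the other games. We use repeatedly that
$I(a)(X)$ and $I(a^d)(Y)$ are disjoint whenever $X$ and $Y$ are.

We prove by induction on $\alpha$ that $h^\alpha=\emptyset$ and that
$Q_j^\alpha\cap\bar Q_j^\alpha=\emptyset$ for all $j$. Put
$\bar P_j^<=\bigcup_{\beta<\alpha}\bar P_j^\beta$ and
$\bar Q_j^<=\bigcup_{\beta<\alpha}\bar Q_j^\beta$. Then
\begin{equation}\label{eq:stage}
  X_\alpha\subseteq\bigcup_{j}\Bigl(\bigcap_{i\ne j}\bar P_i^<\ \cap
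  \bigcup_{i\in N(j)}\bar Q_i^<\Bigr).
\end{equation}
Call $\beta\le\alpha$ \emph{good} if $Q_i^\beta\cap\bar Q_i^<=\emptyset$ for
all $i$. Every $\beta<\alpha$ is good, by monotonicity and the induction
hypothesis.

For good $\beta$, \eqref{eq:stage} gives
\begin{equation}\label{eq:first}
  X_\alpha\cap\textstyle\bigcap_iQ_i^\beta=\emptyset,
\end{equation}
and therefore $P_j^\alpha\cap\bar P_j^\beta=\emptyset$. So $P_j^\alpha$ is
disjoint from $\bar P_j^<$, and \eqref{eq:stage} yields
$X_\alpha\cap P_j^\alpha\subseteq\bigcup_{i\in N(j)}\bar Q_i^<$. For good
$\beta$, it follows that $X_\alpha\cap P_j^\alpha$ is disjoint from
$\bigcap_{i\in N(j)}Q_i^\beta$. Hence
\begin{equation}\label{eq:second}
  Q_j^\alpha\cap\bar Q_j^\beta=\emptyset.
\end{equation}
Applying \eqref{eq:second} to all $\beta<\alpha$ shows that $\alpha$ is good.
Now \eqref{eq:first} and \eqref{eq:second} for $\beta=\alpha$ complete the
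induction.
\end{proof}

In the algebra below, the approximants of $\dia{g^*}\bot$ are finite sets that
grow forever. Their union is not in the algebra, and the least fixpoint is
forced to be much larger.

\begin{definition}[The Algebra $\BB_k$]
Let $\mathbf 3=\{0,\half,1\}$, where $\half$ is read as ``unknown''. A
\emph{column} is a map $c\colon L\to\mathbf 3$, and $H$ is the finite set of
all columns. Let $R$ consist of the columns $c$ for which there is a $j$ such
that $c(a_i)=0$ for all $i\ne j$ and $c(b_i)=0$ for some $i\in N(j)$. For each
$\ell\in L$ we define a nonempty set $R_\ell\subseteq H$ and a column $c_\ell$:
\begin{itemize}
\item[$-$] $R_{a_j}=R$. The column $c_{a_j}$ is $1$ on all the $b_i$, and
$\half$ elsewhere.
\item[$-$] $R_{b_j}=\{c\in R\mid c(a_j)=1\}$. The column $c_{b_j}$ is $1$ on
the $b_i$ with $i\in N(j)$, and $\half$ elsewhere.
\end{itemize}
The carrier of $\BB_k$ consists of the finite and the cofinite subsets of
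$H\times\NN$. We call $H\times\{n\}$ the $n$-th \emph{row}. For $\ell\in L$, we
put $(c,n)\in I(\ell)(X)$ iff
\begin{enumerate}
\item[(B1)] $R_\ell\times[0,n)\subseteq X$,
\item[(B2)] if $c(\ell)\ne1$, then $X$ is cofinite, and
\item[(B3)] if $c(\ell)=0$, then $\{c_\ell\}\times[n,\infty)\subseteq X$.
\end{enumerate}
All other atomic actions denote the identity, and all atomic tests denote
$\emptyset$.
\end{definition}

If $R_\ell\times\NN\not\subseteq X$, then $I(\ell)(X)$ is finite. Otherwise $X$
is cofinite, and so is $I(\ell)(X)$. Thus $I(\ell)$ maps $\BB_k$ to itself.
Each of (B1)--(B3) defines a filter, so the axioms (meet) are true in $\BB_k$
for every atomic action.

\begin{lemma}[Refutation]\label{lem:refute}
If $X\in\BB_k$ and $I(g)(X)\subseteq X$, then $I(h)(X)\ne\emptyset$.
\end{lemma}
\begin{proof}
Suppose that $R\times[0,n)\subseteq X$. For $m\le n$ and $c(a_j)=1$, we get
$(c,m)\in I(P_j)(X)$. So $R_{b_j}\times[0,n)\subseteq X\cap I(P_j)(X)$, and
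therefore
\begin{equation}\label{eq:fire}
  (c,n)\in I(Q_j)(X)\quad\text{whenever }c(b_j)=1.
\end{equation}
In particular, $(c_{a_j},n)\in\bigcap_iI(Q_i)(X)$ and
$(c_{b_j},n)\in\bigcap_{i\in N(j)}I(Q_i)(X)$. By (B3), $(c_\ell,n)\in Y$ and
$c(\ell)=0$ imply $(c,n)\in I(\ell^d)(Y)$. Hence $(c,n)\in I(\bar P_j)(X)$
whenever $c(a_j)=0$, and $(c,n)\in I(\bar Q_j)(X)$ whenever $c(b_j)=0$. By the
definition of $R$, this gives $R\times\{n\}\subseteq I(g)(X)\subseteq X$.

By induction, $R\times\NN\subseteq X$, and \eqref{eq:fire} holds for all $n$.
So $X$ and all the sets $I(Q_j)(X)$ are infinite, hence cofinite. Their
intersection $I(h)(X)$ is not empty.
\end{proof}

It remains to prove that $\BB_k$ is $k$-closed. A least fixpoint can only fail
to exist if there is a gap between its approximants from below and its prefixed
points from above. We describe such a gap by a three-valued function on
columns. We then show that $k$ such functions carry too little information to
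keep the gap open.

\begin{definition}[Profiles \& Support]
The \emph{information order} on $\mathbf 3$ is given by $\half\sqsubseteq0$ and
$\half\sqsubseteq1$. It extends pointwise to columns and to other functions
into $\mathbf 3$. A \emph{profile} is a $\sqsubseteq$-monotone map
$H\to\mathbf 3$. We identify $\ell\in L$ with the profile $c\mapsto c(\ell)$.
The operations $\min$, $\max$ and $\rho\mapsto1-\rho$ are
$\sqsubseteq$-monotone. A \emph{polynomial} is an expression built with them
and the constants $0$ and $1$.

For a tuple $\vec\rho$ of profiles and $A\subseteq L$, let $\gen(\vec\rho,A)$
be the set of profiles that are $\sqsubseteq$ some polynomial in $\vec\rho$ and
$A$. This set is closed under the three operations. We write $\gen(A)$ if the
tuple is empty.

A profile \emph{separates} $\ell$ if it is $1$ on $R_\ell$ and $0$ at $c_\ell$.
The tuple $\vec\rho$ \emph{supports} $A$ if each $\ell\in A$ is separated by a
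member of $\gen(\vec\rho,A)$. We write $\|A\|$ for the number of actions $b_j$
in $A$.
\end{definition}

\begin{lemma}[Small Supports]\label{lem:small}
Suppose that a tuple $\vec\rho$ of length $r\le k$ supports $A$, and that
$\|A\|\le4k$. Then $\|A\|\le2k$. If $r=0$, then $A=\emptyset$.
\end{lemma}
\begin{proof}
Let $J_A=\{j\mid b_j\in A\}$. For each $j\in J_A$, choose a point
$i_j\in N(j)$ that lies neither in $J_A$ nor in $N(j')$ for any other
$j'\in J_A$. This is possible, because at most $4k+(4k-1)<q$ points are
excluded. For $E\subseteq J_A$, let $c_E$ be the column that is $\half$ on all
the $a_i$, is $0$ on $b_{i_j}$ for $j\in E$, and is $1$ on the other $b_i$.

For $j\in J_A$, let $\tau_j$ be a polynomial in $\vec\rho$ and $A$ that
separates $b_j$. If $j\notin E$, then $c_{b_j}\sqsubseteq c_E$, and so
$\tau_j(c_E)=0$. If $j\in E$, change $c_E$ to $1$ on $a_j$ and to $0$ on the
other $a_i$. This gives a column of $R_{b_j}$ above $c_E$, and so
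$\tau_j(c_E)\ne0$. All the columns $c_E$ agree on $A$. Therefore the tuple
$\vec\rho(c_E)\in\mathbf 3^r$ determines $E$, which gives
$2^{\|A\|}\le3^r\le4^k$.

If $r=0$, it follows that $A$ contains only actions $a_j$. These are all
$\half$ at $c_{a_j}$. So a polynomial in $A$ that is $0$ at $c_{a_j}$ is $0$
everywhere, and it does not separate $a_j$. Hence $A=\emptyset$.
\end{proof}

Let $\vec\rho$ have length at most $k$. The union of two sets supported by
$\vec\rho$ is supported by $\vec\rho$. By Lemma~\ref{lem:small}, there is
therefore a largest supported set $A$ with $\|A\|\le2k$. We denote it by
$\supp(\vec\rho)$. It can only grow when the tuple is extended, and it is
unchanged if the entries are complemented. Moreover:
\begin{enumerate}
\item[(S1)] If a member of $\gen(\vec\rho,\supp(\vec\rho))$ separates $\ell$,
then $\ell\in\supp(\vec\rho)$.
\item[(S2)] If $\vec\rho$ has length less than $k$ and
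$\tau\in\gen(\vec\rho,\supp(\vec\rho,\tau))$, then
$\supp(\vec\rho,\tau)\subseteq\supp(\vec\rho)$.
\item[(S3)] If each entry of $\vec\rho$ is the constant $0$ or $1$, then
$\supp(\vec\rho)=\emptyset$.
\end{enumerate}
For (S1), apply Lemma~\ref{lem:small} to $\supp(\vec\rho)\cup\{\ell\}$. In
(S2), the hypothesis implies that $\vec\rho$ alone supports
$\supp(\vec\rho,\tau)$. Property (S3) is the case $r=0$ of the lemma.

\begin{definition}[Brackets]
A \emph{bracket} is a sequence $\xi=(X_t,Y_t)_{t\in\NN}$ of pairs from $\BB_k$
with $X_t\subseteq X_{t+1}\subseteq Y_{t+1}\subseteq Y_t$. Its \emph{limit}
$\lim\xi\colon H\times\NN\to\mathbf 3$ is $1$ on $\bigcup_tX_t$, is $0$ outside
$\bigcap_tY_t$, and is $\half$ elsewhere. The bracket \emph{has the profile}
$\rho$ if $\lim\xi(c,n)=\rho(c)$ for all $c$ and all sufficiently large $n$.
\end{definition}

Monotone maps act on brackets termwise, and the complement of $\xi$ is
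$(\neg Y_t,\neg X_t)_t$. On limits, the operations $\cap$, $\cup$, $\neg$
become $\min$, $\max$, $1-(\cdot)$. An element of $\BB_k$ gives a constant
bracket, whose profile is $0$ or $1$.

\begin{lemma}[Atomic Actions]\label{lem:box}
For every bracket $\xi$ and every $\ell\in L$, the bracket $I(\ell)(\xi)$ has a
profile $\tau$. If $\xi$ has a profile $\rho$, then $\tau\in\gen(\emptyset)$,
or else $\tau=\ell$ and $\rho$ separates $\ell$.
\end{lemma}
\begin{proof}
Let $X=\bigcup_tX_t$ and $Y=\bigcap_tY_t$. By (B1)--(B3), in all sufficiently
late rows the set of columns where $\lim I(\ell)(\xi)$ is $1$ equals
\[
  \begin{cases}
    \emptyset &\text{if } R_\ell\times\NN\not\subseteq X,\\
    \{c\mid c(\ell)=1\} &\text{if } R_\ell\times\NN\subseteq X
       \text{ and all $X_t$ are finite},\\
    H &\text{otherwise.}
  \end{cases}
\]
If $R_\ell\times\NN\subseteq Y$, then all $Y_t$ are cofinite. So the set of
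columns where the limit is $0$ eventually equals
\[
  \begin{cases}
    H &\text{if } R_\ell\times\NN\not\subseteq Y,\\
    \{c\mid c(\ell)=0\} &\text{if } R_\ell\times\NN\subseteq Y
       \text{ and $(c_\ell,n)\notin Y$ for infinitely many $n$},\\
    \emptyset &\text{otherwise.}
  \end{cases}
\]
These sets are $\sqsubseteq$-upward closed, so they define a profile $\tau$. If
$\tau$ omits the value $1$ or the value $0$, then $\tau\sqsubseteq0$ or
$\tau\sqsubseteq1$. Otherwise both middle cases apply. Then $\tau=\ell$, and
$\rho$ is $1$ on $R_\ell$ and $0$ at $c_\ell$.
\end{proof}

\begin{definition}[Guards \& Tame Maps]
Let $r\le k$. A monotone map $U\colon\BB_k^r\to\BB_k$ is a \emph{guard} if, for
every tuple $\vec\xi$ of brackets,
\begin{enumerate}
\item[(G1)] $U(\vec\xi)$ has a profile, and
\item[(G2)] this profile lies in $\gen(\supp(\vec\rho))$ whenever $\vec\xi$ has
profiles $\vec\rho$.
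\end{enumerate}
A map is \emph{tame} if it is built from projections and guards with $\cap$ and
$\cup$.
\end{definition}

\begin{theorem}[Existence of Fixpoints]\label{thm:closed}
The algebra $\BB_k$ is $k$-closed.
\end{theorem}
\begin{proof}
We show by induction that every term of width at most $k$ denotes a tame map of
its free variables. Constants are guards. Guards and tame maps are preserved by
De Morgan duality, and by adding dummy arguments up to a total of $k$. So it
suffices to treat $\dia{\ell}$ for $\ell\in L$, and $\mu$.

Let $F$ be tame. If $\vec\xi$ has profiles $\vec\rho$, then $F(\vec\xi)$ has a
profile in $\gen(\vec\rho,\supp(\vec\rho))$. By Lemma~\ref{lem:box} and (S1),
the map $I(\ell)\circ F$ is a guard.

Now let $F(\vec x,y)$ be tame, where $\vec x$ has length less than $k$. In an
expression for $F$, replace the projection $y$ by $\emptyset$ and leave the
guards as they are. The resulting map $F_0$ satisfies
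$F_0\subseteq F\subseteq F_0\cup y$. So $F$ and $F_0$ have the same prefixed
points in $y$. If $\vec\xi$ and $\zeta$ have profiles $\vec\rho$ and $\tau$,
then (G2) shows that
\begin{equation}\label{eq:profile}
  F_0(\vec\xi,\zeta)\ \text{ has a profile in }\
  \gen(\vec\rho,\supp(\vec\rho,\tau)).
\end{equation}

\emph{The least fixpoint exists.} Fix $\vec Z$ in $\BB_k$, with its constant
profiles $\vec\rho$, and put $T(y)=F_0(\vec Z,y)$. Suppose that $T$ has no
least prefixed point. Then the sets $X_t=T^t(\emptyset)$ increase strictly. The
prefixed points are closed under intersection, so there is also a strictly
decreasing sequence $(Y_t)_t$ of them. The limit of the bracket
$\xi=(X_t,Y_t)_t$ takes each of the values $0$ and $1$ infinitely often.

We have $T(X_t)=X_{t+1}$ and $T(T(Y_t))\subseteq T(Y_t)\subseteq Y_t$. Hence
\[
  \lim\xi\ \sqsubseteq\ \lim T(\xi)\ \sqsubseteq\ \lim T(T(\xi)).
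\]
By (G1), $T(\xi)$ has a profile $\tau$. By the first inequality, $\tau$ takes
both values $0$ and $1$. By the second inequality and \eqref{eq:profile},
$\tau\in\gen(\vec\rho,\supp(\vec\rho,\tau))$. Now (S2) and (S3) give
$\supp(\vec\rho,\tau)=\emptyset$. So $\tau\sqsubseteq0$ or $\tau\sqsubseteq1$,
which is a contradiction.

\emph{The least fixpoint is tame.} Let $M(\vec x)$ be the least prefixed point.
The map $M$ is monotone, and $M(\vec x)=F_0(\vec x,M(\vec x))$. So $M$ is built
from projections and from the maps $U(\vec x,M(\vec x))$, where $U$ ranges over
the guards in $F_0$. We show that these maps are guards. They inherit (G1) from
$U$. If $\vec\xi$ has profiles $\vec\rho$, it follows that $M(\vec\xi)$ has a
profile $\tau$. By \eqref{eq:profile},
$\tau\in\gen(\vec\rho,\supp(\vec\rho,\tau))$. So
$\supp(\vec\rho,\tau)\subseteq\supp(\vec\rho)$ by (S2), and (G2) is inherited
as well.
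\end{proof}

\begin{corollary}[Parikh's Conjecture Is False]\label{cor:parikh}
The valid formula $\varphi_2$ is not derivable in $\Par$, even with the axioms
\textup{(meet)} for all atomic actions.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:closed} and Lemma~\ref{lem:terms}(3), every derivable
formula is true in $\BB_2$. The value of $\dia{g^*}\bot$ is a prefixed point of
$I(g)$. So $\varphi_2$ is not true in $\BB_2$, by Lemma~\ref{lem:refute}. It is
valid by Lemma~\ref{lem:valid}.
\end{proof}

\section{Second Incompleteness Theorem: Finite Calculi}
\label{sec:finite}

We now show that the calculus cannot be repaired by finitely many ordinary
axioms and rules.

\begin{definition}[Schematic Rules]
A \emph{schematic rule} consists of finitely many premises and a conclusion,
all of them formulas. An axiom is a rule without premises. The \emph{instances}
of a rule are obtained by uniformly substituting formulas for atomic tests and
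games for atomic actions. We write the rule as $\gamma/\phi$, where $\gamma$ is
the conjunction of the premises. It \emph{preserves $D$-validity} if every
instance with $D$-valid premises has a $D$-valid conclusion.
\end{definition}

For example, $\Par$ is given by finitely many schematic rules, once the
tautologies are replaced by a finite basis.

\begin{lemma}[Admissible Rules]\label{lem:admissible}
Suppose that $\gamma/\phi$ preserves $D$-validity and that some instance of
$\gamma$ is $D$-valid. Then $\gamma\models_\emptyset\phi$.
\end{lemma}
\begin{proof}
Otherwise there is a finite model on a set $S$ in which $\gamma$ is true and
$\phi$ fails at some state $u_0$. Evaluating the $D$-valid instance of $\gamma$
in a one-state $D$-model gives a model of $\gamma$ on a single state $*$. Let
$I^+$ be the disjoint union of these two models, on $S^+=S\cup\{*\}$. Then
$\gamma$ is true in $I^+$.

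For $v\in S$, choose distinct atomic actions $d_v$, and satisfiable Boolean
formulas $e_v$ that are mutually exclusive and exhaustive. By
Lemma~\ref{lem:terms}(1), we may define the formula
\[
  G=\nu x.\textstyle\bigwedge_{v\in S}
    \bigl(\dia{d_v}(x\land e_v)\land\dia{d_v^d}\top\bigr).
\]
Put $E_v=G\land e_v$ for $v\in S$, put $E_*=\neg G$, and put
$E_X=\bigvee_{v\in X}E_v$ for $X\subseteq S^+$. In every model, $X\mapsto E_X$
is a Boolean homomorphism. Define the games $o_v=d_v;E_v?$ for $v\in S$, and
$o_*=\id$. Let $u$ and $v$ lie in the same component of $S^+$. At any state of
any model where $E_u$ holds, $\dia{o_v}E_X$ holds iff $v\in X$.

Consider the substitution $\sigma$ given by
\[
  p^\sigma=E_{I^+(p)},\qquad
  a^\sigma=\textstyle\bigsqcup_{u\in S^+}
     \bigl(E_u?;\bigsqcup_{U}\bigsqcap_{v\in U}o_v\bigr),
\]
where $U$ ranges over the subsets of the component of $u$ with
$u\in I^+(a)(U)$. Then $\dia{a^\sigma}E_X\leftrightarrow E_{I^+(a)(X)}$ is
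valid. By induction, so are $\dia{f^\sigma}E_X\leftrightarrow E_{I^+(f)(X)}$
and $\psi^\sigma\leftrightarrow E_{I^+(\psi)}$, for all $f$ and $\psi$. For
loops, the approximants on the two sides correspond, and they stabilize after
finitely many steps.

Hence $\gamma^\sigma$ is valid. Now take a $D$-model on $S$ in which $e_v$
holds exactly at $v$ and $d_v$ jumps deterministically to $v$. There $G$ is
true, so $\phi^\sigma$ fails at $u_0$. This contradicts the assumption on the
rule.
\end{proof}

\begin{lemma}[Valid Terms]\label{lem:validterm}
For each valid closed term $s$ there is a $k$ such that $s$ is true in every
$k$-closed algebra.
\end{lemma}
\begin{proof}
With one modality this follows from Fact~\ref{fact:esv}. A derivation is sound
in every algebra in which its finitely many fixpoints exist.

Suppose that $s$ uses the actions $a_1,\dots,a_r$. Replace $\dia{a_i}t$ by
$\Box(p_i\land\Box t)$, and $\dia{a_i^d}t$ by the dual expression, where the
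$p_i$ are new atomic tests. The resulting term $s'$ is valid and has one
modality. Fix a derivation of $s'$.

Given an algebra $B$, interpret the old atomic tests diagonally in $B^{r+1}$.
Interpret $p_i$ as the $i$-th unit vector, and put
\[
  \Box(X_0,\dots,X_r)=
  (X_1\lor\dots\lor X_r,\ I(a_1)(X_0),\dots,I(a_r)(X_0)).
\]
By Beki\'c's rule for simultaneous fixpoints, the coordinates of the fixpoints
in the derivation are given by finitely many terms over $B$. These terms do not
depend on $B$, apart from their constants. If $k$ bounds their widths and $B$
is $k$-closed, then $s'$ is true in $B^{r+1}$.

Coordinate $0$ of $\Box(p_i\land\Box\vec X)$ is $I(a_i)(X_0)$. By induction on
terms, coordinate $0$ of the value of $s'$ is the value of $s$.
\end{proof}

\begin{lemma}[Sound Rules]\label{lem:transfer}
If $\gamma\models_\emptyset\phi$, then there is a $k$ such that all instances
of $\gamma/\phi$ preserve truth in every $k$-closed algebra.
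\end{lemma}
\begin{proof}
Write $\gamma$ and $\neg\phi$ as closed terms. For a term $t$, let $t^z$ result
from conjoining $z$ to the argument of every modality $\dia{a}$ and
$\dia{a^d}$. Put $G=\nu z.\gamma^z$. We claim that $G\land(\neg\phi)^G$ is
unsatisfiable.

Suppose that it holds somewhere in a model $I$, and identify $G$ with its
extension. Define a model $I'$ on $G$ by $I'(p)=G\cap I(p)$ and
$I'(a)(X)=G\cap I(a)(X)$. By monotonicity,
$G\cap I(a^d)(X)\subseteq I'(a^d)(X)$ for $X\subseteq G$. An induction on terms
now gives $G\cap I(t^G)\subseteq I'(t)$. In this induction, the value of each
free variable in $I'$ is assumed to contain the intersection of $G$ with its
value in $I$. Since $G=I(\gamma^G)$, the formula $\gamma$ is true in $I'$ while
$\phi$ fails somewhere. This proves the claim.

By Lemma~\ref{lem:validterm}, there is a $k_0\ge2$ such that
$G\land(\neg\phi)^G$ has the value $0$ in all $k_0$-closed algebras. If
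$\gamma$ is true in such an algebra, then $1$ is a fixpoint of $\gamma^z$. So
$G=1$, and $\phi$ is true.

Finally, let $B$ be $(k_0+1)$-closed and let $\sigma$ be a substitution.
Reinterpret each $p$ as $I(p^\sigma)$ and each $a$ as $I(a^\sigma)$. The map
$I(a^\sigma)$ is defined by a term of width at most $2$ with at most one free
variable. Substituting such terms for modalities increases the width by at most
$1$. So the new algebra is $k_0$-closed. In it, each formula $\psi$ has the
value that $\psi^\sigma$ has in $B$. Thus $k=k_0+1$ has the required property.
\end{proof}

\begin{theorem}[No Finite Axiomatization]\label{thm:nonfinite}
Let $D$ be any set of atomic actions, and let $\mathcal H$ be a finite set of
schematic rules that preserve $D$-validity. For all sufficiently large $k$, the
valid formula $\varphi_k$ is not derivable from $\mathcal H$ and the axioms
\textup{(meet)} for $D$. Consequently, no finite set of schematic rules,
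together with these axioms, derives exactly the $D$-valid formulas.
\end{theorem}
\begin{proof}
Every line of a derivation is $D$-valid. So a rule can only be used if it has
an instance with $D$-valid premises. By Lemmas~\ref{lem:admissible}
and~\ref{lem:transfer} and Theorem~\ref{thm:closed}, each such rule preserves
truth in $\BB_k$ for all large $k$. There are finitely many rules, and the
axioms (meet) are true in $\BB_k$. Hence, for large $k$, all derivable formulas
are true in $\BB_k$. By Lemma~\ref{lem:refute}, $\varphi_k$ is not.

For the last assertion, note that the rules of a system that derives exactly
the $D$-valid formulas must preserve $D$-validity.
\end{proof}

\section{Related Work}
\label{sec:related}

Our starting point is \cite{Mam16}, from which we take the distinction between
arbitrary and non-angelic actions. Its calculi need only Boolean intermediate
assertions, and they also synthesize strategies. Theorem~\ref{thm:complete}
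covers a much larger theory, at the price of using arbitrary formulas as
intermediate assertions.

Parikh's calculus is known to be complete for the dual-free fragment
\cite{Par85} and for the iteration-free fragment \cite{PP03}. The proof for the
full logic in \cite{EHKMV19} used the completeness of the system $\mathsf{Clo}$
of \cite{AL17}, which was refuted in \cite{Klo23}. Corollary~\ref{cor:parikh}
shows that this gap cannot be filled. The closest positive result is due to
Abou El Wafa and Platzer \cite{AP24}. They add sabotage games, prove
completeness by reduction to the $\mu$-calculus, and derive a complete
extension of Parikh's calculus. They leave open whether any extension is
needed. Our calculus adds one classical rule and handles global hypotheses. Its
completeness proof does not use a completeness theorem for the $\mu$-calculus.

Kozen's axiomatization is complete for the full $\mu$-calculus \cite{Wal00} and
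for its monotone variant \cite{ESV19}. Theorem~\ref{thm:closed} shows that
derivations in these systems need unbounded width, even for formulas with a
single fixpoint. This is a proof-theoretic counterpart of the strictness of the
variable hierarchy \cite{BGL07}. For flat fixpoint logics, Kozen's axiom and
rule are complete under syntactic restrictions on the loop body
\cite{SV10,SV18}. The algebra $\BB_2$ is a normal modal algebra, so it shows
that some such restriction is necessary.

Several ideas in our proofs come from earlier work. The names, the thinning
order, the resets, and Lemma~\ref{lem:trace} follow Safra's construction
\cite{Saf88} as adapted in \cite{Jun09,Sti13}. Sprenger and Dam \cite{SD03}
replace cyclic reasoning by induction on approximants, in a language with
ordinal variables. In \S\ref{sec:complete} the approximants are formulas of
Game Logic itself. The search for a counterexample was guided by Berardi and
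Tatsuta \cite{BT19}, who separate explicit induction from cyclic proofs in
first-order logic by means of a nonstandard model. Profiles use Kleene's
three-valued connectives. Lemma~\ref{lem:admissible} is in the spirit of the
substitution arguments that are customary in proofs of structural completeness.

\section{Discussion \& Conclusion}
\label{sec:conclusion}

Invariants suffice for the Hoare theories of \cite{Mam16}. Once the players may
exchange roles, Parikh's invariant-based calculus fails already for a single
loop, even though every formula of Game Logic is available as an invariant. No
finite collection of schematic rules corrects this. Scott induction does, and
it does so in the presence of arbitrary hypotheses and non-angelic actions.

We have not extended the synthesis calculus of \cite{Mam16} to the full
language, and we have not tried to minimize the counterexample.
Theorem~\ref{thm:nonfinite} concerns rules whose premises are formulas. It does
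not exclude a finite quasi-equational axiomatization of game equivalence in the
style of Kleene algebra, since an equation between games quantifies over all
postconditions. We leave the existence of such an axiomatization open.

\end{document}
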